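\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\let\epsilon=\varepsilon
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}{{\bf Proof:}}{\hfill $\Box$ \bigbreak}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{The Diligent Bureaucrat:\\
Hardness and Approximation for Jobs with Several Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonpreemptive scheduling of $n$ jobs, each of which may run in any one of several time windows. Our main result is that the number of machines needed to complete all jobs cannot be approximated within a factor of $o(\sqrt{\log n/\log\log n})$, unless NP has quasi-polynomial-time algorithms. This holds even when one machine suffices. It improves exponentially on the $\Omega(\log\log n)$ bound of Chuzhoy and Naor, and it shows that the $O(\log n/\log\log n)$ ratio of randomized rounding is within a square of the best possible. Two windows per job already force a polylogarithmic ratio.

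For maximizing the number of jobs completed, we give a deterministic $(3/2+\epsilon)$-approximation. This improves the ratio $e/(e-1)+\epsilon$ of Chuzhoy, Ostrovsky, and Rabani for job interval selection.
\end{abstract}

\section{Introduction}

Arkin, Bender, Mitchell, and Skiena~\cite{ABMS} studied a lazy bureaucrat, who receives jobs with arrival times and deadlines and wants to accomplish as little as he can. They showed that his nonpreemptive problem has no good approximation. They contrasted this with the traditional objectives, which usually can be approximated well~\cite{BGNS}, and they traced the difference to the rule that the bureaucrat may not idle while work is available.

This paper takes up the other side of that comparison. How well can one schedule a {\em diligent\/} bureaucrat, who wants the jobs done and may idle whenever it helps? We allow a job to offer more than one opportunity to perform it.

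\begin{quote}
{\em Example.}\quad A clerk has two one-hour meetings to hold. The auditor is free from 9:00 to 10:00 and again from 2:00 to 3:00. The supplier is free only from 9:30 to 10:30. If the clerk starts on the first task available, the office must either lose the supplier or assign a second clerk. If she waits half an hour, she can hold both meetings herself.
\end{quote}

The office thus faces two questions: how many clerks it needs to finish everything, and how much a given staff can finish. For the first, the known bounds on the approximation ratio, $\Omega(\log\log n)$ and $O(\log n/\log\log n)$, have been exponentially far apart since 2004. We show that the right ratio is a power of $\log n$. For the second, we improve a bound that dates from 2001.

\subsection{The Model}
\label{sec:model}

There are $n$ jobs, and each has a list of {\em windows}. A window consists of an arrival time $a$, a deadline $d$, and a processing time $t$, all integers, with $0<t\le d-a$. To {\em execute\/} a job is to choose one of its windows and an interval $(b,b+t]\subseteq(a,d]$. A job is executed at most once, and executions on the same machine must be disjoint. There is no preemption and no busy requirement. All logarithms are to base~2.

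\subsubsection{Objective Functions}

\begin{enumerate}
\item {\em Minimize the number of machines.} All jobs must be executed on identical machines. Once the executions are chosen, the number of machines needed is the largest number of executions that share a point in time.
\item {\em Maximize the throughput.} There is one machine, and the number of executed jobs is to be as large as possible.
\end{enumerate}

\subsubsection{Special Cases of the Model}

An instance is {\em uniform\/} if each job has the same processing time in all of its windows. The jobs of~\cite{ABMS} are those with one window.

An instance is {\em discrete\/} if $t=d-a$ in every window, so that each job comes with an explicit list of intervals. For such instances, objective~(1) is known as {\em discrete machine minimization\/} and objective~(2) as {\em job interval selection}. A discrete instance is {\em laminar\/} if any two of its intervals are nested or disjoint.

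Objective~(2) includes the case of many machines, even unrelated ones, because their time axes can be laid end to end.

\begin{figure}[t]
\begin{center}
\begin{tabular}{|l|c||l|}
\hline
{\bf Instance} & {\bf Objective} & {\bf Approximation ratio}\\
\hline\hline
Discrete and laminar & 1 & $\Omega((\log n/\log\log n)^{1/2})$\\
Uniform, $O(\log\log n)$ windows per job & 1 & $\Omega((\log n/\log\log n)^{1/2})$\\
Uniform, two windows per job & 1 & $\Omega((\log n/\log\log n)^{1/3})$\\
\hline
General & 2 & $3/2+\epsilon$ in polynomial time\\
\hline
\end{tabular}
\end{center}
\caption{The bounds proved here. The lower bounds assume $\mathrm{NP}\not\subseteq\mathrm{QP}$.}
\label{fig:results}
\end{figure}

\subsection{Our Results}

Figure~\ref{fig:results} lists the results. We write QP for deterministic time $2^{(\log s)^{O(1)}}$ on inputs of size~$s$.

\subsubsection{Minimizing the Number of Machines}

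Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial-time algorithm can tell instances that fit on one machine from instances that need $\Omega(\sqrt{\log n/\log\log n})$ machines (Theorem~\ref{thm:main}). With a fixed number $k\ge2$ of windows per job, the exponent $1/2$ becomes $(k-1)/(2k-1)$. In contrast, if every job has one window and one machine suffices, then a schedule on $O(1)$ machines can be found in polynomial time~\cite{CGKN}. The difficulty therefore begins with the second window.

The reduction nests $L$ levels of jobs, and it follows $M$ separate places on the time axis, called tracks, through all the levels. When the input formula is unsatisfiable, each level can be made to occupy half of the tracks. When it is satisfiable, each level occupies at most one, and later jobs can steer around it. The same number of tracks serves at every level. As a result, the size of the instance is singly exponential in a power of the gap, rather than doubly exponential.

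\subsubsection{Maximizing Throughput}

We give a deterministic $(3/2+\epsilon)$-approximation for any number of windows per job (Theorem~\ref{thm:throughput}). The usual proof that the greedy algorithm has ratio~2 assigns each interval of an optimal schedule a charge of at least one. We observe that the intervals of charge exactly one are the edges of a graph on the current schedule. If there are many of them, this graph contains a small improvement.

\subsection{Related Work}

Randomized rounding~\cite{RT} approximates discrete machine minimization within $O(\log n/\log\log n)$. Chuzhoy and Naor~\cite{CN} proved a lower bound of $\Omega(\log\log n)$, assuming that NP is not contained in $\mathrm{DTIME}(n^{O(\log\log\log n)})$; this assumption is weaker than ours. We take from them the plan of nesting levels of jobs built from Raz's verifier~\cite{Raz}. Comparing the answers of many provers is an idea of Feige~\cite{Feige}. Nearly logarithmic hardness is known for the more general problem of congestion minimization in directed graphs~\cite{AZ,CGKT}, but those results do not cover intervals on a line. For one window per job, Chuzhoy, Guha, Khanna, and Naor~\cite{CGKN} use $O(\OPT^2)$ machines.

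Job interval selection is MAX SNP-hard, and the greedy algorithm has ratio~2~\cite{Spieksma,BGNS}. Chuzhoy, Ostrovsky, and Rabani~\cite{COR} obtained $e/(e-1)+\epsilon\approx1.582$, the best ratio we know of in the literature. For one window per job on identical machines, the ratio has since dropped to $1.551$~\cite{ILM}, $4/3$~\cite{AGTW}, $17/13$~\cite{TX}, and $12/11$~\cite{Chern}, each up to an additive $\epsilon$. We do not improve on that special case. Our algorithm uses the logarithmic-size improvements of Berman and F\"urer~\cite{BF}. It finds them by color coding~\cite{AYZ}, as Sviridenko and Ward~\cite{SW} and Cygan~\cite{Cygan} did for set packing.

\section{Minimizing the Number of Machines}
\label{sec:hard}

This section proves our main theorem.

\begin{thm}
\label{thm:main}
Assume $\mathrm{NP}\not\subseteq\mathrm{QP}$. In each case below there is a constant $\gamma>0$ such that no polynomial-time algorithm distinguishes $n$-job instances that fit on one machine from those that need at least $\gamma(\log n/\log\log n)^{\beta}$ machines:
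\begin{enumerate}
\item[(a)] discrete laminar instances, with $\beta=1/2$;
\item[(b)] uniform instances having $O(\log\log n)$ windows per job, with $\beta=1/2$;
\item[(c)] uniform instances having at most $k$ windows per job, for fixed $k\ge2$, with $\beta=\frac{k-1}{2k-1}$.
\end{enumerate}
This holds even if all numbers in the input are $O(n)$.
\end{thm}

The reduction starts from a 3SAT formula $\varphi$ of size $s$. It has two integer parameters, $L\ge4$ and $k$, where $2\le k\le\log L$. Put
\[
M=32\left\lceil L^{k/(k-1)}\right\rceil,\qquad G=2\cdot4^kM .
\]
Both $M$ and $G$ are $L^{O(1)}$. The instance that we build fits on one machine if $\varphi$ is satisfiable, and it needs at least $L/2$ machines otherwise.

\subsection{Label Cover}

An instance of {\sc Label Cover} consists of a bipartite graph with sides $V$ and $Z$, alphabets $\Sigma$ and $\Sigma'$, and a map $\pi_{vz}:\Sigma\to\Sigma'$ for each edge $vz$. Labelings $\sigma:V\to\Sigma$ and $\tau:Z\to\Sigma'$ {\em satisfy\/} the edge $vz$ if $\pi_{vz}(\sigma(v))=\tau(z)$. We use the following standard consequence of the PCP theorem and parallel repetition.

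\begin{thm}[\cite{ALMSS,Raz,Feige}]
\label{thm:lc}
Given $\varphi$ and $0<\delta\le1/2$, one can construct in time $s^{O(\log(1/\delta))}$ an instance of {\sc Label Cover} with the following properties. All vertices of $Z$ have the same degree $D\ge1$, and $D,|\Sigma|,|\Sigma'|\le(1/\delta)^{O(1)}$. If $\varphi$ is satisfiable, some pair of labelings satisfies all edges. Otherwise, every pair satisfies at most a $\delta$ fraction of them.
\end{thm}

We fix such an instance with $\delta=1/G^2$.

\begin{lem}
\label{lem:disagree}
Suppose that $\varphi$ is unsatisfiable. For any labelings $\sigma_1,\ldots,\sigma_G$ of $V$, there is a vertex $z\in Z$ with neighbors $v_1,\ldots,v_G$, not necessarily distinct, such that the $G$ labels $\pi_{v_gz}(\sigma_g(v_g))$ are all different.
\end{lem}

\begin{pf}
Choose $z$ uniformly, and choose its neighbors $v_1,\ldots,v_G$ uniformly and independently. Fix $g\ne g'$. Let $\tau$ be the random labeling in which each $y\in Z$ picks a uniform neighbor $v$ and takes the label $\pi_{vy}(\sigma_{g'}(v))$. The probability that the $g$-th and $g'$-th labels agree is the expected fraction of edges satisfied by $(\sigma_g,\tau)$, so it is at most $\delta$. Hence some two labels agree with probability at most $\binom G2\delta<1$.
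\end{pf}

\subsection{Tracks and Safe Groups}

We call the elements of $[M]=\{1,\ldots,M\}$ {\em tracks}. A {\em pattern\/} of depth $\ell\le L$ is a set of {\em marks\/} $(r,i)\in[\ell]\times[M]$, with exactly $M/2$ marks for each $r\in[\ell]$. We say that the mark $(r,i)$ is at level $r$ and on track $i$. The pattern also gives each mark a {\em parent}, which is either a mark at a smaller level or the symbol $\bot$.

For a mark $\omega$, let $\cov(\omega)$ be the set of tracks of $\omega$ and of its ancestors. Put $\cov(\bot)=\emptyset$. Thus $|\cov(\omega)|\le L$. A {\em group\/} is a set of $k$ tracks. It is {\em safe\/} if it is not contained in $\cov(\omega)$ for any mark $\omega$.

When $\varphi$ is satisfiable, the occupied tracks will form one of the sets $\cov(\omega)$, although the reduction does not know which. A job that may use any track of a safe group will therefore always find one free. The next lemma provides a short list of safe groups that cannot all be served by a few tracks.

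\begin{lem}
\label{lem:groups}
For every pattern one can find, in time $2^{O(M)}$, safe groups $K_1,\ldots,K_G$ such that every set of $M/2$ tracks contains one of them.
\end{lem}

\begin{pf}
We first count the unsafe groups. Given an unsafe group $K$, take a mark $\omega$ of smallest level with $K\subseteq\cov(\omega)$, and let $\omega'$ be its parent. Then $K\not\subseteq\cov(\omega')$, so $K$ consists of the track of $\omega$ and $k-1$ tracks of $\cov(\omega')$. There are at most $LM/2$ marks, and hence at most
\[
\frac{LM}{2}\cdot\frac{L^{k-1}}{(k-1)!}
\]
unsafe groups.

Call a set of $M/2$ tracks a {\em half}. Since $k\le M/4$, a half contains at least $(M/4)^k/k!$ groups. The ratio of the first bound to the second is
\[
\frac{k\,4^kL^k}{2M^{k-1}}\le\frac{k\,4^k}{2\cdot32^{k-1}}=\frac{16k}{8^k}\le\frac12 .
\]
Thus every half contains at least $\frac12(M/4)^k/k!$ safe groups, which is at least a $4^{-k}/2$ fraction of all groups.

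By averaging, for any collection of halves there is a safe group contained in at least a $4^{-k}/2$ fraction of them. Choose such a group by exhaustive search, discard the halves that contain it, and repeat. After $G$ steps, at most $2^M(1-4^{-k}/2)^G\le2^Me^{-M}<1$ halves remain. If we finish early, we fill the list with repetitions.
\end{pf}

\subsection{The Construction}

\subsubsection{Histories and Jobs}

We define {\em histories\/} of depth $0,\ldots,L$ by induction. Each history has a pattern of the same depth. The only history of depth 0 is the empty sequence.

Let $h$ be a history of depth $\ell<L$, and let $K_1^h,\ldots,K_G^h$ be the groups that Lemma~\ref{lem:groups} gives for its pattern. We associate three kinds of objects with $h$:

\begin{itemize}
\item {\em Jobs.} There is one job $J(h,g,v)$ for each $g\in[G]$ and $v\in V$.

\item {\em Records.} The job $J(h,g,v)$ has one record $(g,v,\alpha,\omega)$ for each $\alpha\in\Sigma$ and each $\omega$ that is a mark of $h$ or $\bot$. The {\em track\/} of this record is the smallest element of $K_g^h\setminus\cov(\omega)$. This set is nonempty because $K_g^h$ is safe.

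\item {\em Extensions.} An extension $E$ of $h$ consists of a vertex $z\in Z$ and a set of $M/2$ records $(g,v,\alpha,\omega)$ of $h$. We require that these records have different tracks, that each of their vertices $v$ is a neighbor of $z$, and that their labels $\pi_{vz}(\alpha)$ are all different.
\end{itemize}

Appending an extension $E$ to $h$ gives a history $hE$ of depth $\ell+1$. Its pattern is that of $h$, together with one new mark for each record in $E$. A record $(g,v,\alpha,\omega)$ with track $i$ gives the mark $(\ell+1,i)$, with parent $\omega$.

Informally, a record is a way to execute a job. It asserts that $v$ has label $\alpha$ and that the occupied tracks are those in $\cov(\omega)$. An extension is a set of assertions of which no two can be correct.

We now count. Let $U$ bound the number of records of a history, and let $B$ bound its number of extensions. Given $z$, an extension selects at most one record for each track, so we may take
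\[
U=G\,|V|\,|\Sigma|\,(LM+1),\qquad B=|Z|\,\bigl(1+GD\,|\Sigma|\,(LM+1)\bigr)^M .
\]
Since $G,D,|\Sigma|,M\le L^{O(1)}$ and $|V|,|Z|\le s^{O(\log L)}$, we have
\begin{equation}
\label{eq:size}
\log(UB)=O\bigl((M+\log s)\log L\bigr).
\end{equation}

\subsubsection{The Time Axis}

Define lengths by
\[
\Lambda_L=1,\qquad \lambda_\ell=B\Lambda_{\ell+1},\qquad \Lambda_\ell=(3U+1)\lambda_\ell\qquad(0\le\ell<L).
\]
Each history $h$ of depth $\ell$ receives, for each track $i$, a time interval $X(h,i)$ of length $\Lambda_\ell$, called a {\em region}. The regions of the empty history are $M$ consecutive intervals starting at time~0.

Suppose that $h$ has depth $\ell<L$ and that its regions have been placed. Divide $X(h,i)$ into $3U+1$ {\em blocks\/} of length $\lambda_\ell$. To each job of $h$ that has $q\ge1$ records with track $i$, give a window made of $2q+1$ consecutive blocks, with processing time $3\lambda_\ell$. The windows use at most $3U$ blocks, so we can make them disjoint and still set aside one {\em spare block\/} outside all of them. Assign the $q$ even-numbered blocks of each window to the $q$ records. The block assigned to a record is its {\em slot}.

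It remains to place the regions of the next depth. Divide every block into $B$ equal pieces, and number the extensions of $h$ with distinct elements of $[B]$. Let $E$ be extension number $p$. If $E$ has a record with track $i$, then $X(hE,i)$ is the $p$-th piece of that record's slot. Otherwise it is the $p$-th piece of the spare block of $X(h,i)$. In both cases $X(hE,i)\subseteq X(h,i)$. By induction, all regions of the same depth are disjoint.

This defines the {\em uniform version\/} of the instance. The job $J(h,g,v)$ has at most one window for each track of $K_g^h$, so it has at most $k$ windows. In the {\em discrete version}, the list of intervals of a job is just the list of its slots. The discrete version is laminar. Both versions have the following two properties.

\begin{description}
\item[(P1)] Every execution of a job contains one of that job's slots.
\item[(P2)] For each slot of a job, some execution of the job contains that slot, and meets no other slot or spare block of the same depth.
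\end{description}

These are immediate in the discrete version. In the uniform version, rescale a window to $(0,2q+1]$, so that its slots are $(2j-1,2j]$ for $j\in[q]$. An execution is an interval $(b,b+3]$ with $0\le b\le2q-2$. The first slot that begins at or after $b$ begins before $b+2$, which gives~(P1). The execution $(2j-2,2j+1]$ gives~(P2).

\subsection{Analysis}

\begin{lem}
\label{lem:yes}
If $\varphi$ is satisfiable, then all jobs fit on one machine.
\end{lem}

\begin{pf}
Let $(\sigma,\tau)$ satisfy all edges. By induction on depth, we declare some records and marks to be {\em true}. For a history $h$, let $\omega(h)$ be its true mark of largest level, or $\bot$ if it has no true mark. A record $(g,v,\alpha,\omega)$ of $h$ is true if $\alpha=\sigma(v)$ and $\omega=\omega(h)$. A mark is true if it comes from a true record.

In an extension with vertex $z$, every true record has $\pi_{vz}(\alpha)=\tau(z)$. The labels in an extension are all different, so at most one of its records is true. Hence each level has at most one true mark, and $\omega(h)$ is well defined. Moreover, the parent of a true mark is the preceding true mark, or $\bot$ if there is none. The true marks of $h$ are therefore exactly the marks among $\omega(h)$ and its ancestors, and so
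\begin{equation}
\label{eq:true}
\cov(\omega(h))=\{\,i:\mbox{$h$ has a true mark on track $i$}\,\}.
\end{equation}

Each job has exactly one true record. Execute the job over the slot of this record, as in~(P2). Jobs of the same depth have disjoint windows, so they do not overlap.

Now take a job of a history $h$ of depth $\ell$, and let $i$ be the track of its true record. Its execution lies in $X(h,i)$, and $i\notin\cov(\omega(h))$ by the definition of the track of a record. Fix $r<\ell$; we show that no job of depth $r$ is executed in $X(h,i)$. There are two cases.

(1) The pair $(r+1,i)$ is not a mark of $h$. Then $X(h,i)$ lies in a spare block of depth $r$.

(2) The pair $(r+1,i)$ is a mark of $h$. Then $X(h,i)$ lies in the slot of the record that gave this mark. This slot has depth $r$, and by~(\ref{eq:true}) the record is not true.

Our executions of depth $r$ meet no spare block of that depth, and they meet only those slots of that depth whose records are true. In both cases they avoid $X(h,i)$. Thus no two executions overlap.
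\end{pf}

\begin{lem}
\label{lem:no}
If $\varphi$ is unsatisfiable, then every schedule uses at least $L/2$ machines.
\end{lem}

\begin{pf}
Fix a schedule. By~(P1), we can {\em select\/} for each job a record whose slot lies in the job's execution. We claim that every history $h$ of depth less than $L$ has an extension consisting of selected records.

For $g\in[G]$ and $v\in V$, let $\sigma_g(v)$ be the label $\alpha$ in the selected record of $J(h,g,v)$. Take $z$ and $v_1,\ldots,v_G$ from Lemma~\ref{lem:disagree}. Let $\rho_g$ be the selected record of $J(h,g,v_g)$, and let $T$ be the set of tracks of $\rho_1,\ldots,\rho_G$. The track of $\rho_g$ is in $K_g^h$, so $T$ meets every group $K_g^h$. By Lemma~\ref{lem:groups}, fewer than $M/2$ tracks lie outside $T$. We can therefore pick $M/2$ of the records $\rho_g$ with different tracks. Together with $z$, they form an extension. This proves the claim.

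Applying the claim $L$ times gives a history $h$ of depth $L$ all of whose marks come from selected records. It has $LM/2$ marks, so some track $i$ carries at least $L/2$ of them. The slots of the corresponding records all contain $X(h,i)$. They belong to jobs of different depths, so at least $L/2$ jobs run throughout $X(h,i)$.
\end{pf}

\noindent{\bf Proof of Theorem~\ref{thm:main}:}
The instance has at most $U(B+1)^L$ jobs, and its time axis has length $M((3U+1)B)^L$. By~(\ref{eq:size}), both are at most
\begin{equation}
\label{eq:n}
n=2^{\lceil cL(M+\log s)\log L\rceil}
\end{equation}
for an absolute constant $c$. Add unit jobs with disjoint unit windows at the end of the time axis until there are exactly $n$ jobs. All numbers are then at most $2n$, and the construction takes time polynomial in $n$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, an algorithm that distinguishes one machine from $L/2$ machines decides whether $\varphi$ is satisfiable.

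We may assume that $s$ is large. Let $L$ be the power of two with $\log s\le L<2\log s$.

For (a) and (b), take $k=\log L$. Then $L\le L^{k/(k-1)}\le4L$, so $M=\Theta(L)$ and $\log n=\Theta(L^2\log L)$. Hence $L=\Theta(\sqrt{\log n/\log\log n})$ and $k=O(\log\log n)$. The discrete version gives~(a), and the uniform version gives~(b).

For (c), use the uniform version with the given $k$. Now $\log n=\Theta(L^{(2k-1)/(k-1)}\log L)$, so $L=\Theta((\log n/\log\log n)^{(k-1)/(2k-1)})$.

In all cases $\log n=O(\log^3s\,\log\log s)$. A polynomial-time distinguishing algorithm would thus put 3SAT in QP.\hfill$\Box$\bigbreak

For constant $L$, the size in~(\ref{eq:n}) is polynomial in $s$. Taking $k=2$ gives the following.

\begin{cor}
For uniform instances with at most two windows per job, it is strongly NP-hard to approximate the number of machines within any constant factor.
\end{cor}

\noindent{\em Remark.}\quad The proof of Theorem~\ref{thm:main} also excludes quasi-polynomial-time algorithms. It does not determine the exponent of $\log n$ for discrete instances, which we now know lies between $1/2$ and~$1$. The square root arises because a point covered $L/2$ times is exhibited by a history with $\Theta(L^2)$ marks.

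\section{Maximizing Throughput}
\label{sec:throughput}

We turn to objective~(2) from Section~\ref{sec:model}.

\begin{thm}
\label{thm:throughput}
For every fixed $\epsilon>0$, there is a deterministic polynomial-time algorithm that executes at least $\OPT/(3/2+\epsilon)$ jobs.
\end{thm}

We treat discrete instances first and then reduce the general case to them.

\subsection{Discrete Instances}

Let $N$ be the total number of intervals in the lists, and fix an integer $q\ge1$. Each interval belongs to one job. Intervals are {\em compatible\/} if they are pairwise disjoint and belong to different jobs.

Consider a schedule $A_1,\ldots,A_m$, where $m\ge1$, with right endpoints $e_1<\cdots<e_m$. The points $e_1,\ldots,e_{m-1}$ cut the line into $m$ {\em cells\/} $C_1,\ldots,C_m$, where each cut point belongs to the cell on its left. Thus $A_u\subseteq C_u$. For an interval $I$, define
\[
\Gamma(I)=\{\,u\in[m]:\mbox{$I$ meets $C_u$, or $I$ and $A_u$ belong to the same job}\,\}.
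\]
The {\em charge\/} of $I$ is the number of points $e_1,\ldots,e_m$ that lie in $I$, plus one if the job of $I$ is in the schedule. We call $I$ {\em light\/} if its charge is exactly one.

A light interval either lies in one cell and belongs to a scheduled job, or meets at most two cells and belongs to an unscheduled job. In both cases $1\le|\Gamma(I)|\le2$. The {\em exchange graph\/} has vertex set $[m]$ and one edge or loop $\Gamma(I)$ for each light interval $I$. Note that light intervals that overlap meet a common cell, so their edges share a vertex.

An {\em augmenting chain\/} consists of a simple path in the exchange graph, possibly a single vertex, and two more edges with all their ends on the path, such that all of these intervals are compatible. Suppose that the path has $p$ vertices. Delete $A_u$ for each of them, and insert the $p+1$ intervals of the chain. By the definition of $\Gamma$, the result is a schedule with $m+1$ jobs.

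\begin{lem}[Berman and F\"urer~\cite{BF}]
\label{lem:bf}
There is an absolute constant $C$ with the following property. Every multigraph, with loops allowed, that has $m\ge1$ vertices and at least $(1+1/q)m$ edges contains a subgraph with at most $Cq\log(m+1)$ vertices and more edges than vertices.
\end{lem}

Call a chain {\em short\/} if its path has at most $p_0=\lceil Cq\log(N+1)\rceil$ vertices.

\begin{lem}
\label{lem:chain}
If there are at least $(1+1/q)m$ compatible light intervals, then there is a short augmenting chain.
\end{lem}

\begin{pf}
Apply Lemma~\ref{lem:bf} to the edges of these intervals. Inside the resulting subgraph, take a minimal subgraph with more edges than vertices. It is connected, has minimum degree at least two, and has exactly one more edge than it has vertices. So it has one of two forms.

(1) It consists of two cycles that share one vertex or are joined by a path. Delete from each cycle an edge at its point of attachment.

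(2) It consists of three internally disjoint paths from a vertex $u$ to a vertex $u'$. Delete the first edge of one path and the last edge of another.

In each case a simple path through all the vertices remains. With the two deleted edges, it forms a short augmenting chain.
\end{pf}

\begin{lem}
\label{lem:find}
If a short augmenting chain exists, one can be found in time $N^{O(q)}$.
\end{lem}

\begin{pf}
Try every compatible pair $I,I'$ of light intervals as the two extra edges. Discard all edges that are incompatible with $I$ or with $I'$. We need a simple path with at most $p_0$ vertices that contains the set $F=\Gamma(I)\cup\Gamma(I')$ and whose edges are compatible. Nonconsecutive edges of a simple path share no vertex, so their intervals are disjoint. It is thus enough that consecutive edges be disjoint and that no vertex or job be repeated.

The path involves fewer than $2p_0$ vertices and jobs. By~\cite{AYZ}, one can construct in time $2^{O(p_0)}N^{O(1)}$ a family of colorings of the vertices and jobs with $2p_0$ colors, such that any at most $2p_0$ of these objects receive different colors in some coloring. For each coloring, we search for a path whose vertices and jobs all have different colors, by dynamic programming. A state records the last vertex, the last edge if there is one, the set of colors used, and the subset of $F$ visited. A transition appends an edge that is disjoint from the last edge, provided that its job and its new vertex have two different unused colors. We accept once all of $F$ is visited. Since $|F|\le4$, there are $2^{O(p_0)}N^{O(1)}=N^{O(q)}$ states.
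\end{pf}

\subsection*{The Algorithm:}

Begin with any one interval, and repeat the following steps.

\begin{enumerate}
\item Look for an interval $I$ of charge zero. Its job is unscheduled, and it lies either to the right of $e_m$ or inside some $(e_{u-1},e_u)$, where $e_0=-\infty$. In the first case add $I$ to the schedule. In the second case replace $A_u$ by $I$.
\item If there is no interval of charge zero, look for a short augmenting chain and apply it.
\item If neither exists, stop.
\end{enumerate}

\begin{lem}
\label{lem:ratio}
The algorithm stops in time $N^{O(q)}$ with a schedule of $m$ jobs, where $\OPT\le\bigl(\frac32+\frac1{2q}\bigr)m$.
\end{lem}

\begin{pf}
A replacement in Step~1 keeps the schedule feasible, since $A_u$ is the only scheduled interval that meets $(e_{u-1},e_u)$. It decreases $e_u$ and leaves the other endpoints unchanged. Hence at most $N^2$ replacements occur in a row. Every other move increases $m$, which gives the time bound.

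Consider the charges of the intervals of an optimal schedule when the algorithm stops. These intervals are compatible, so each point $e_u$ and each scheduled job is counted at most once. The total charge is therefore at most $2m$. No charge is zero, and by Lemma~\ref{lem:chain} fewer than $(1+1/q)m$ charges equal one. Thus $2\,\OPT-(1+1/q)m\le2m$.
\end{pf}

\subsection{Arbitrary Windows}

A long window may allow exponentially many start times. The next lemma shows that polynomially many are enough.

\begin{lem}
\label{lem:discrete}
For each fixed integer $K\ge3$, one can compute in polynomial time a list of executions for each job, so that the resulting discrete instance has throughput at least $(1-2/K)\OPT$.
\end{lem}

\begin{pf}
Let $P$ be the set of all arrival times and deadlines. Let $Q$ be the set of numbers $x+it$, where $x\in P$, $t$ is a processing time, and $0\le i\le n$ is an integer. List each execution whose start time is a point of $Q$ plus a sum of at most $2K$ processing times. We modify an optimal schedule so that it uses only listed executions.

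First, consider consecutive points $x<x'$ of $P$ such that at least $K$ executions lie inside $(x,x']$. Delete the execution, if any, that has $x$ in its interior. Then run the jobs inside $(x,x']$ from time $x$, without idling, in nondecreasing order of length. This is feasible because their windows contain $(x,x']$. Over all such pairs, at most $\OPT/K$ jobs are deleted. A rearranged job of length $t$ starts by time $x+(n-1)t$, so the closure of its execution contains a point of $Q$.

It follows that the closed interval spanned by any $K$ consecutive executions contains a point of $Q$. Indeed, either it contains a point of $P\subseteq Q$, or these executions have been rearranged.

Next, divide the schedule into runs of $K$ consecutive executions, where the last run may be shorter. In the span of each full run, choose a {\em cut point\/} from $Q$, and delete any execution that has it in its interior. This deletes at most $\OPT/K$ more jobs. The cut points divide the line into parts that hold at most $2K$ executions each.

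Finally, go from left to right and move each execution as early as its window, its part, and the preceding execution allow. Each start time is now an arrival time or a cut point, plus at most $2K$ processing times.
\end{pf}

Theorem~\ref{thm:throughput} follows from Lemmas~\ref{lem:ratio} and~\ref{lem:discrete}, with $q$ and $K$ of order $1/\epsilon$.

\medskip
\noindent{\em Remark.}\quad The charging argument counts jobs and does not extend directly to weights. We leave open whether the weighted sum of completed jobs can be approximated within $3/2+\epsilon$.

\begin{thebibliography}{99}

\bibitem{AYZ} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. {\em J. ACM}, 42(4):844--856, 1995.

\bibitem{AZ} M.~Andrews and L.~Zhang. Almost-tight hardness of directed congestion minimization. {\em J. ACM}, 55(6), 2008.

\bibitem{ABMS} E.~M. Arkin, M.~A. Bender, J.~S.~B. Mitchell, and S.~S. Skiena. The Lazy Bureaucrat scheduling problem. {\em Information and Computation}, 184(1):129--146, 2003.

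\bibitem{AGTW} A.~Armbruster, F.~Grandoni, A.~Tinguely, and A.~Wiese. Improved approximation algorithms for non-preemptive throughput maximization. arXiv:2603.29451, 2026.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. {\em J. ACM}, 45(3):501--555, 1998.

\bibitem{BGNS} A.~Bar-Noy, S.~Guha, J.~Naor, and B.~Schieber. Approximating the throughput of multiple machines in real-time scheduling. {\em SIAM J. Comput.}, 31(2):331--352, 2001.

\bibitem{BF} P.~Berman and M.~F\"urer. Approximating maximum independent set in bounded degree graphs. In {\em Proc.~5th SODA}, pages 365--371, 1994.

\bibitem{Chern} M.~Cherniavskii, M.~Koshelev, A.~Kupavskii, S.~Moiseev, F.~Ozhegov, and A.~Shekhovtsov. A $(12/11+\epsilon)$-approximation for nonpreemptive throughput maximization. arXiv:2611.24201, 2026.

\bibitem{CGKN} J.~Chuzhoy, S.~Guha, S.~Khanna, and J.~Naor. Machine minimization for scheduling jobs with interval constraints. In {\em Proc.~45th FOCS}, pages 81--90, 2004.

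\bibitem{CGKT} J.~Chuzhoy, V.~Guruswami, S.~Khanna, and K.~Talwar. Hardness of routing with congestion in directed graphs. In {\em Proc.~39th STOC}, pages 165--178, 2007.

\bibitem{CN} J.~Chuzhoy and J.~Naor. New hardness results for congestion minimization and machine scheduling. {\em J. ACM}, 53(5):707--721, 2006. Preliminary version in STOC 2004.

\bibitem{COR} J.~Chuzhoy, R.~Ostrovsky, and Y.~Rabani. Approximation algorithms for the job interval selection problem and related scheduling problems. {\em Math. Oper. Res.}, 31(4):730--738, 2006. Preliminary version in FOCS 2001.

\bibitem{Cygan} M.~Cygan. Improved approximation for 3-dimensional matching via bounded pathwidth local search. In {\em Proc.~54th FOCS}, pages 509--518, 2013.

\bibitem{Feige} U.~Feige. A threshold of $\ln n$ for approximating set cover. {\em J. ACM}, 45(4):634--652, 1998.

\bibitem{ILM} S.~Im, S.~Li, and B.~Moseley. Breaking $1-1/e$ barrier for nonpreemptive throughput maximization. {\em SIAM J. Discrete Math.}, 34(3), 2020.

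\bibitem{RT} P.~Raghavan and C.~D. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. {\em Combinatorica}, 7(4):365--374, 1987.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. {\em SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem{Spieksma} F.~C.~R. Spieksma. On the approximability of an interval scheduling problem. {\em J. Scheduling}, 2:215--227, 1999.

\bibitem{SW} M.~Sviridenko and J.~Ward. Large neighborhood local search for the maximum set packing problem. In {\em Proc.~40th ICALP}, pages 792--803, 2013.

\bibitem{TX} W.~Tong and Y.~Xu. Coordinating boundaries: improved approximation algorithms for unweighted non-preemptive throughput maximization. arXiv:2610.34656, 2026.

\end{thebibliography}
\end{document}
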